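\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\title{Subexponential strong property (T) for universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\Tse}{\ensuremath{(\mathrm{T}_{\mathrm{se}})}}

\begin{document}
\maketitle

\begin{abstract}
We study Hilbert space representations of $SL_n(\Z[x_1,\dots,x_k])$ whose norms grow subexponentially. For $n$ large in terms of $k$, we show that they all admit Kazhdan projections and have vanishing first cohomology. This is the subexponential form of Lafforgue's strong property (T). The main analytic tool is an estimate for long products of Kazhdan projections, obtained from the three lines theorem.
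\end{abstract}

\tableofcontents
\parskip=6pt
\parindent=0pt

\section*{Introduction}

Property (T) says that the projection onto the invariant vectors of a unitary representation is a uniform limit of averages over the group. Lafforgue's strong property (T) \cite{La} asks for the same when the norms of the representation are allowed to grow slowly. It was introduced as an obstruction to a method for proving the Baum--Connes conjecture. It later entered the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH}, where it is applied to representations of subexponential growth.

Lattices in higher rank simple groups have strong property (T). The non-uniform case, which includes $SL_3(\Z)$, is due to de la Salle \cite{dlS1}. The proofs use harmonic analysis on a maximal compact subgroup of the ambient group.

The \emph{universal lattices} $SL_n(\Z[x_1,\dots,x_k])$ are the basic linear Kazhdan groups for which no such ambient group is available. Property (T) was proved for $n\geq 3$ by Shalom and Vaserstein \cite{Sh,Va}, and by another method in \cite{EJ}. Mimura \cite{Mi1} proved the fixed point property for uniformly bounded representations on Hilbert spaces when $n\geq4$. Oppenheim \cite{Op2} proved it for isometric actions on all uniformly convex spaces when $n\geq 3$. These arguments all use an invariant norm. As far as we know, it is open whether the universal lattices have strong property (T), and the conclusion was not known even for all representations of polynomial growth. For other coefficient rings the problem is posed by Chatterji and Kassabov in \cite[Question 7]{CK}.

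In this paper we solve the problem for all subexponential growth rates, provided that $n$ is large.

\subsection*{Main results}

A \emph{weight} is a non-decreasing function $w:[0,\infty)\to[1,\infty)$ with $\log w(r)=o(r)$. We write $|g|$ for word length, and $E_n(R)$ for the group generated by the elementary matrices over a ring $R$.

\begin{mainthm}\label{main}
Let $n>18\cdot14^k$. Let $\Gamma$ be $SL_n(\Z[x_1,\dots,x_k])$, or $E_n(R)$ for a commutative ring $R$ with $k$ generators. For every weight $w$ there are $s,C>0$ and a finitely supported probability measure $\mu$ on $\Gamma$ with the following property. If $\pi$ is a representation of $\Gamma$ on a Hilbert space and
\[
\|\pi(g)\|\leq w(|g|)\,\e^{s|g|}\qquad(g\in\Gamma),
\]
then
\begin{enumerate}
\item there is a projection $P$ onto the invariant vectors, commuting with $\pi(\Gamma)$, such that $\|\pi(\mu)^j-P\|\leq C2^{-j}$ for all $j$;
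\item every affine action with linear part $\pi$ has a fixed point, that is, $H^1(\Gamma,\pi)=0$.
\end{enumerate}
\end{mainthm}

The proof is completed in Section \ref{sec:induction}. For bounded $w$ the theorem follows from Mimura's result. Note that it covers $E_n(\Z[\alpha])$ for every $\alpha\in\C$ and $n>252$, with constants independent of $\alpha$.

Theorem \ref{main} falls short of strong property (T) itself. Lafforgue requires one exponent $s$ that works for all constant weights, whereas our $s$ depends on $w$. We do not prove this uniformity, and we do not treat small $n$.

In an isometric representation, averaging operators are contractions and can be composed freely. In our setting each averaging projection may have large norm, so a product of $\ell$ of them could be exponentially large. This loss would swamp the exponential gain coming from commutator relations. Our second result shows that the loss does not occur, in any group.

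\begin{mainthm}\label{mainproducts}
In a representation of subexponential growth of a finitely generated group, fix finitely many group elements and finitely many Kazhdan projections of subgroups. Then all products of $\ell$ of these operators have norm at most $\e^{o(\ell)}$.
\end{mainthm}

This is Theorem \ref{products} below. It lets us average exactly over all Laurent polynomials of degree at most $d$ in a root subgroup, at a subexponential cost (Section \ref{sec:roots}). In Section \ref{sec:global} we let $d\to\infty$ in a product of averages over two opposite unipotent groups. The idea of enlarging such a product one root at a time, using estimates in Heisenberg groups, is due to Oppenheim \cite{Op1,Op2}; see also \cite{dLdlS}. We conclude by factorising the limit along two overlapping Levi subgroups. This step takes the place of the distance-minimising arguments of Shalom \cite{Sh} and Mimura \cite{Mi2}, which need an invariant norm.

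\section{Kazhdan projections at subexponential growth}

This section contains the functional analysis that we need. Hilbert spaces are complex and need not be separable. A bound $\e^{o(\ell)}$ means a bound $C_\varepsilon\e^{\varepsilon\ell}$ for every $\varepsilon>0$.

\subsection{Definitions and permanence properties}

A representation $\pi$ of a finitely generated group on a Hilbert space $H$ is {\bf subexponential} if $\|\pi(g)\|\leq w(|g|)$ for some weight $w$. This is preserved by pull-back to finitely generated groups, by induction from subgroups of finite index, by ultrapowers, and by passing to the contragredient $g\mapsto\pi(g^{-1})^*$.

Given a representation $\pi$ and a subgroup $\Gamma$, let $\cC(\Gamma)$ be the norm closed convex hull of $\pi(\Gamma)$. It is closed under products. An operator $Q$ is \emph{left invariant} under $\Gamma$ if $\pi(g)Q=Q$ for all $g\in\Gamma$, and \emph{right invariant} if $Q\pi(g)=Q$.

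\begin{defn}
A {\bf Kazhdan projection} of $\Gamma$ is an element $P_\Gamma\in\cC(\Gamma)$ which is left and right invariant under $\Gamma$. A finitely generated group has {\bf property \Tse} if it has a Kazhdan projection in each of its subexponential representations.
\end{defn}

If $Q\in\cC(\Gamma)$ is left invariant and $Q'\in\cC(\Gamma)$ is right invariant, then
\begin{equation}\label{unique}
Q=Q'Q=Q'.
\end{equation}
So $P_\Gamma$ is unique. It is an idempotent onto the $\Gamma$-invariant vectors, and it commutes with the normaliser of $\Gamma$.

\begin{lemma}\label{product}
Suppose that $\Gamma_1$ and $\Gamma_2$ have Kazhdan projections $P_1$ and $P_2$. Let $U\leq\Gamma_2$ be normalised by $\Gamma_1$, with $\Gamma_2\subset\Gamma_1U$. Then $P_1P_2=P_2P_1=P_{\Gamma_1U}$.
\end{lemma}

\begin{proof}
For $u\in U$ and $g\in\Gamma_1$ we have $\pi(u)\pi(g)P_2=\pi(g)P_2$. Hence $P_1P_2$ is left invariant under $U$ as well as under $\Gamma_1$. Likewise $P_2P_1$ is right invariant under $\Gamma_1U$, and \eqref{unique} applies.
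\end{proof}

The next lemma is a version of a standard argument; compare \cite{dlS2}.

\begin{lemma}\label{criterion}
Let $\Sigma$ be a finite symmetric generating set of $\Gamma$. Suppose that in every subexponential representation
\[
\inf_{Q\in\cC(\Gamma)}\ \max_{g\in\Sigma}\|(\pi(g)-1)Q\|=0.
\]
Then $\Gamma$ has \Tse\ and satisfies the conclusion of Theorem \ref{main}.
\end{lemma}

\begin{proof}
Fix a weight $w$. For an affine action write $\delta(v)=\max_{g\in\Sigma}\|gv-v\|$. Consider the affine actions on separable Hilbert spaces $H$ with linear part bounded by $w$ and with $\delta(0)\leq1$. Each defines a linear representation on $H\oplus\C$ bounded by $(1+|g|)w(|g|)$. Apply the hypothesis to the direct sum of a set of representatives. After translating and scaling, we get a finitely supported probability measure $\mu$ such that $\delta(\mu v)\leq\delta(v)/4$ in every affine action with linear part bounded by $w$.

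For some $s>0$ we then have $\delta(\mu v)\leq\delta(v)/2$ whenever the linear part is bounded by $w(|g|)\e^{s|g|}$. Otherwise an ultraproduct of counterexamples with $s\to0$, normalised by $v=0$ and $\delta(0)=1$, would contradict the choice of $\mu$.

Since $\|\mu v-v\|\leq C\delta(v)$, the points $\mu^jv$ converge geometrically to a fixed point. For a linear action $\delta(v)\leq C\|v\|$, so $\pi(\mu)^j$ converges in norm, at the stated rate, to a left invariant operator. Applying this to the contragredient and taking adjoints gives a right invariant element of $\cC(\Gamma)$. Now use \eqref{unique}.
\end{proof}

\begin{lemma}\label{finiteindex}
Property \Tse\ passes to quotients and to subgroups of finite index.
\end{lemma}

\begin{proof}
The case of quotients is clear. Let $\Gamma_0\leq\Gamma$ have index $q$ and let $\pi_0$ be a subexponential representation of $\Gamma_0$. We may assume that $\pi_0$ has a trivial direct summand. In the induced representation $\pi$, write $P_\Gamma=\lim\pi(\mu_j)$ with finitely supported probability measures $\mu_j$. The compression of $P_\Gamma$ to the summand of the trivial coset is $\lim\pi_0(\mu_j|_{\Gamma_0})$, and it is left and right invariant under $\Gamma_0$. As $\pi$ contains $\ell^2(\Gamma/\Gamma_0)$, we have $\mu_j(\Gamma_0)\to1/q$. So $q$ times the compression is a Kazhdan projection of $\Gamma_0$.
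\end{proof}

We use the following case of \cite[Theorem 1.3]{dlS1}. There are $s>0$ and finitely supported probability measures $\mu_j$ on $SL_3(\Z)$ such that $\pi(\mu_j)$ converges in norm to a left and right invariant operator, for every Hilbert space representation with $\sup_g\e^{-s|g|}\|\pi(g)\|<\infty$. In particular $SL_3(\Z)$ has \Tse. In the appendix we deduce the starting point of our induction.

\begin{prop}\label{base}
The group $SL_3(\Z)\ltimes\Z^3$ has \Tse.
\end{prop}

\subsection{Products of Kazhdan projections}

We place each Kazhdan projection in a holomorphic family of dampened averages and interpolate.

\begin{thm}\label{products}
Let $\pi$ be a subexponential representation of a finitely generated group $G$. Let $\Sigma\subset G$ be finite, and let $P_1,\dots,P_q$ be Kazhdan projections of subgroups of $G$. Then every product $W$ of $\ell$ factors from $\pi(\Sigma)\cup\{P_1,\dots,P_q\}$ satisfies $\|W\|\leq\e^{o(\ell)}$, uniformly in the choice of factors.
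\end{thm}

\begin{proof}
Choose finitely supported probability measures $\mu_i$ on the subgroups such that $\Delta_i=\pi(\mu_i)-P_i$ has norm at most $1/4$. Then $\pi(\mu_i)^p=P_i+\Delta_i^p$ for $p\geq1$. The function
\[
P_i(z)=P_i+(1-z)\sum_{p\geq1}z^{p-1}\Delta_i^p
\]
is holomorphic for $|z|<4$ and satisfies $P_i(1)=P_i$. For $0\leq z<1$ it is the average
\begin{equation}\label{dampened}
P_i(z)=(1-z)\sum_{p\geq1}z^{p-1}\pi(\mu_i)^p .
\end{equation}
Let $W(z)$ be obtained from $W$ by replacing each $P_i$ by $P_i(z)$. There is $M\geq1$, independent of $W$, with $\|W(z)\|\leq M^\ell$ for $|z|\leq3$.

Fix $0<\varepsilon<1$ and put $b=1/\cosh\varepsilon$. Let $L$ bound the word length on $\Sigma$ and on the supports of the $\mu_i$. Since $b<1$, there is $\delta>0$ such that
\[
(1-z)\sum_{p\geq1}z^{p-1}\e^{\delta Lp}\leq\e^{\varepsilon}\qquad(0\leq z\leq b^2).
\]
In particular $\e^{\delta L}\leq \e^\varepsilon$. Choose $C\geq1$ with $\|\pi(g)\|\leq C\e^{\delta|g|}$ for all $g$. By \eqref{dampened}, $W(z)$ is an average of operators $\pi(g)$, and we apply this bound once to each of them. The result is $\|W(z)\|\leq C\e^{\varepsilon\ell}$ for $0\leq z\leq b^2$.

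The function $\zeta\mapsto W(b^2\cos^2\zeta)$ is bounded by $M^\ell$ on the strip $0\leq\operatorname{Im}\zeta\leq1$, because $\cosh^21<3$. It is bounded by $C\e^{\varepsilon\ell}$ on the real line, and equals $W$ at $\zeta=i\varepsilon$. Hadamard's three lines theorem gives $\|W\|\leq C(\e M)^{\varepsilon\ell}$.
\end{proof}

\begin{rmk}
If only $\|\pi(g)\|\leq C\e^{s|g|}$ is known, the same proof gives an exponential rate that depends on $M$, and hence on $C$. This is why our method does not give an exponent independent of the weight.
\end{rmk}

\subsection{Characters and Schur multipliers}

We will bound spectral radii by passing to an ultrapower, where approximate eigenvectors become eigenvectors. Bounded operators extend to the ultrapower with the same norm, and Kazhdan projections remain Kazhdan projections. The eigenspaces will be studied through characters.

Let $R$ be a commutative ring, $\chi$ a unitary character of $(R,+)$, and $F,F'\subset R$ finite sets. Write $\|\chi\|_{F,F'}$ for the Schur multiplier norm of the matrix $(\chi(ab))_{a\in F,b\in F'}$. It is submultiplicative and continuous in $\chi$, and is unchanged by conjugating $\chi$ or exchanging $F$ and $F'$. Applying the multiplier to the conjugate matrix gives
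\begin{equation}\label{lower}
\|\chi\|_{F,F'}\geq\frac{\sqrt{|F||F'|}}{\|(\chi(ab))_{a,b}\|_{\rm op}} .
\end{equation}

The factorisation through Hilbert space in the next lemma is the device that underlies \cite{La,dlS1}.

\begin{lemma}\label{characters}
Let $V\neq0$ be a closed subspace of a Hilbert space $H$. Let $z$ be a representation of $(R,+)$ on $V$ such that $\|z(ja)\|=o(|j|)$ as $j\to\pm\infty$, for each $a\in R$. Let $\cB\subset B(V)$ be a closed commutative algebra containing $z(R)$. For each character $\omega$ of $\cB$, the character $\chi=\omega\circ z$ is unitary. Moreover:
\begin{enumerate}
\item if $\omega(z(a))=1$ for all $\omega$, then $z(a)=1$;
\item if $z(ab)=\Phi(a)\Psi(b)|_V$ for $a\in F$ and $b\in F'$, where $\Phi(a),\Psi(b)\in B(H)$, then
\[
\|\chi\|_{F,F'}\leq\max_{a\in F}\|\Phi(a)\|\,\max_{b\in F'}\|\Psi(b)\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Unitarity follows from $|\chi(a)|^j\leq\|z(ja)\|$. Part 1 is the Gelfand--Hille theorem \cite{Hi}: an element $u$ of a Banach algebra with spectrum $\{1\}$ and $\|u^j\|=o(|j|)$ as $j\to\pm\infty$ equals $1$. For part 2, take a matrix $c$ and unit vectors $\xi\in\ell^2(F)$, $\xi'\in\ell^2(F')$. The operator $\sum_{a,b}\xi_ac_{ab}\xi'_b\,z(ab)$ is the restriction to $V$ of the product of the row $(\xi_a\Phi(a))$, the matrix $c\otimes1$ and the column $(\xi'_b\Psi(b))$. Its norm is therefore at most $\|c\|_{\rm op}\max\|\Phi\|\max\|\Psi\|$. Now apply $\omega$, which is contractive.
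\end{proof}

\section{Averaging over root subgroups}\label{sec:roots}

In this section we construct projections for root subgroups and prove an estimate for them in Heisenberg groups. From now on, rings are commutative, unital and finitely generated.

\subsection{Elementary groups and blocks}

Write $e_{\alpha\beta}(a)$ for the elementary matrices. For distinct $\alpha,\beta,\gamma$ we have
\begin{equation}\label{steinberg}
e_{\alpha\gamma}(a)e_{\gamma\beta}(b)=e_{\alpha\beta}(ab)\,e_{\gamma\beta}(b)e_{\alpha\gamma}(a).
\end{equation}
For an ideal $I$, let $E_n(R,I)$ be the normal closure in $E_n(R)$ of the $e_{\alpha\beta}(a)$ with $a\in I$. Recall that $R$ has finitely many ideals of each finite index, and that products of such ideals have finite index. We use three standard facts.
\begin{enumerate}
\item[(E1)] In $SL_3(\Z)\ltimes\Z^3$, the word lengths of $e_{\alpha\beta}(t)$ and of $u\in\Z^3$ are $O(\log(2+|t|))$ and $O(\log(2+\|u\|))$; see \cite{LMR}.
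\item[(E2)] For $n\geq3$, the subgroup generated by all $e_{\alpha\beta}(a)$ with $a\in I$ contains $E_n(R,I^2)$ \cite[Proposition 2]{Ti}.
\item[(E3)] If $n\geq5$ and $R/I$ is finite, then $E_n(R,I)$ has finite index in $E_n(R)$.
\end{enumerate}
For (E3), the quotient is an image of the Steinberg group $St_n(R/I)$. This is a perfect central extension of the finite group $E_n(R/I)$ \cite{vdK}, so it is finite by Schur's theorem. By (E1), the growth assumption of Lemma \ref{characters} holds for $z(a)=\pi(e_{\alpha\beta}(a))$ in all the subexponential representations considered below.

Fix $m\geq3$ and a subgroup $\Lambda\leq E_m(R)$ with \Tse. Fix also additive subgroups $A_0\subset A_1\subset\cdots$ with union $R$, such that $A_cA_d\subset A_{c+d}$ and the entries of $\Lambda$ lie in $A_0$.

\emph{Blocks} are disjoint non-empty sets $B_i$ of matrix indices, some of which are declared to be \emph{marked}. A marked block has $m$ elements, and $\Lambda_i$ denotes the copy of $\Lambda$ supported on it. For an unmarked block we put $\Lambda_i=1$. For an additive subgroup $A\subset R$, let $U_{ij}(A)$ be the abelian group generated by the $e_{\alpha\beta}(a)$ with $\alpha\in B_i$, $\beta\in B_j$ and $a\in A$. We consider two conditions on a representation.
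\begin{enumerate}
\item[(A1)] If at least one of $B_i,B_j$ is marked, then $\Lambda_i\Lambda_jU_{ij}(A_d)$ has a Kazhdan projection $P_{ij}(d)$, and $\|P_{ij}(d)\|\leq\e^{o(d)}$.
\item[(A2)] Suppose that $B_j$ and at least one of $B_i,B_l$ are marked, and put $\Delta_{il}(c)=P_{il}(c)-P_{il}(c+1)$. There is $\theta<1$ such that both
\[
P_{ij}(c_1)\Delta_{il}(c)P_{jl}(c_2)\quad\text{and}\quad P_{jl}(c_2)\Delta_{il}(c)P_{ij}(c_1)
\]
have norm at most $\theta^h\e^{o(c_1+c_2)}$ whenever $h=\min(c_1,c_2,c,c_1+c_2-c)\geq1$.
\end{enumerate}

\begin{defn}
The pair $(\Lambda,(A_d))$ is an {\bf averaging system of size $m$} for $R$ if, for every $n$ and every subexponential representation of $E_n(R)$, conditions (A1) and (A2) hold whenever at least $m$ indices lie outside the two or three blocks involved.
\end{defn}

\subsection{Laurent polynomials}

\begin{prop}\label{laurent}
Suppose that $E_m(K)\ltimes K^m$ has \Tse. Put
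\[
R=K[x^{\pm1}],\qquad\Lambda=E_m(K),\qquad A_d=\bigoplus_{|u|\leq d}Kx^u .
\]
Let $G\leq GL_n(R)$ be a finitely generated group containing the groups that occur in (A1), respectively (A2). Suppose that for each marked block $B_i$ involved, $G$ contains a diagonal matrix $\tau_i$ which is $x$ on $B_i$ and $1$ on the other blocks involved. Then (A1), respectively (A2), holds in every subexponential representation $\pi$ of $G$. In particular $(\Lambda,(A_d))$ is an averaging system for $R$.
\end{prop}

\begin{proof}
The last statement follows from the others, since we may let $\tau_i$ be $x^{-1}$ on $m$ of the remaining indices and $1$ elsewhere.

\emph{Step 1: condition (A1).} Suppose that $B_j$ is marked; the other case is the same with columns in place of rows. Each row of $U_{ij}(Kx^u)$ generates with $\Lambda_j$ a copy of $E_m(K)\ltimes K^m$. By Lemma \ref{product}, the groups $\Lambda_jU_{ij}(Kx^u)$ and $\Lambda_i\Lambda_jU_{ij}(Kx^u)$ have Kazhdan projections, and
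\[
P_{ij}(d)=\prod_{u=-d}^d\pi(\tau_j)^{-u}P_{ij}(0)\pi(\tau_j)^u .
\]
After cancellation this is a product of $O(d)$ factors $P_{ij}(0)$ and $\pi(\tau_j)^{\pm1}$. Theorem \ref{products} gives (A1).

\emph{Step 2: a transfer operator.} Let $X_u$, $Y_u$ and $Z_u$ be the Kazhdan projections of
\[
\Lambda_jU_{ij}(Kx^u),\qquad\Lambda_jU_{jl}(Kx^u),\qquad\Lambda_i\Lambda_lU_{il}(Kx^u),
\]
and put $t=\pi(\tau_j)$. Each of the three families is commutative. The group $\Lambda_i\Lambda_lU_{il}(R)$, and hence each $Z_u$, commutes with $t$ and with all $X_v$ and $Y_v$. Put
\[
\bX_h=X_{h-1}\cdots X_0,\qquad\bY_h=Y_{1-h}\cdots Y_0,\qquad\Theta=tX_0Y_0 .
\]
As in Step 1, $\bX_h$ and $\bY_h$ have norm $\e^{o(h)}$.

Consider the subspace of vectors fixed by $U_{il}(Kx^u)$ for $-h\leq u<0$. On it, $U_{ij}(Kx^u)$ commutes with $U_{jl}(Kx^{-v})$ for $0\leq u<v<h$, by \eqref{steinberg}. So $X_u$ commutes there with $Y_{-v}$, by Lemma \ref{product} applied to the restricted groups of operators. On this subspace we therefore have
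\begin{equation}\label{transfer}
\bX_h\bY_h=(X_{h-1}Y_{1-h})\cdots(X_1Y_{-1})(X_0Y_0)=t^{-h}\Theta^h .
\end{equation}

\emph{Step 3: its spectral radius.} Let $H_h$ be the range of $Z_{-h}\cdots Z_{-1}(1-Z_0)$. These closed subspaces decrease with $h$ and are $\Theta$-invariant. We claim that $\Theta$ has spectral radius less than $1$ on one of them.

If not, choose an approximate eigenvector in each $H_h$. In an ultrapower we obtain a unit vector $\xi$ with $\Theta\xi=\lambda\xi$, $|\lambda|\geq1$ and $Z_0\xi=0$. It is fixed by $\Lambda_i\Lambda_l$, and by $U_{il}(Kx^u)$ for all $u<0$. Let $V$ be the space of all vectors in $\ker(\Theta-\lambda)$ that are fixed by $U_{il}(Kx^u)$ for all $u<0$. It is invariant under $U_{il}(R)$.

Since $Z_0\xi\neq\xi$, there are $\alpha\in B_i$, $\beta\in B_l$ and $r\in K$ such that $e_{\alpha\beta}(r)$ moves $\xi$. Apply Lemma \ref{characters} to $z(a)=\pi(e_{\alpha\beta}(a))|_V$ and the closed algebra it generates. We obtain a character $\chi=\omega\circ z$ such that the numbers $\zeta_u=\chi(rx^u)$ satisfy $\zeta_0\neq1$, and $\zeta_u=1$ for $u<0$. Put
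\[
F=\Big\{r\sum_{u=0}^{h-1}\epsilon_ux^u:\epsilon\in\{0,1\}^h\Big\},\qquad F'=\Big\{\sum_{v=0}^{h-1}\delta_vx^{-v}:\delta\in\{0,1\}^h\Big\}.
\]
For $a\in F$ and $b\in F'$, the operator $\bX_h$ absorbs $e_{\alpha\gamma}(-a)$ and $\bY_h$ absorbs $e_{\gamma\beta}(b)$, where $\gamma\in B_j$. So \eqref{steinberg} and \eqref{transfer} give
\[
z(ab)=\lambda^{-h}t^h\,\bX_h\pi(e_{\gamma\beta}(b))\cdot\pi(e_{\alpha\gamma}(-a))\bY_h\big|_V .
\]
Both elementary matrices have length $O(h)$, by Horner's rule with $\tau_j$. Lemma \ref{characters} yields
\begin{equation}\label{smallschur}
\|\chi\|_{F,F'}\leq\e^{o(h)} .
\end{equation}

On the other hand, let $\mathsf M=(\chi(ab))_{a,b}$, and let $\epsilon,\epsilon'$ be independent and uniform in $\{0,1\}^h$. Then
\[
\|\mathsf M\|_{\rm op}^4\leq\operatorname{Tr}\big((\mathsf M\mathsf M^*)^2\big)=2^{4h}\,\E\prod_{v=0}^{h-1}\Big|\frac{1+\rho_v}2\Big|^2,\qquad\rho_v=\prod_{u=v}^{h-1}\zeta_{u-v}^{\,\epsilon_u-\epsilon'_u}.
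\]
The factor with index $v$ depends only on the pairs $(\epsilon_u,\epsilon_u')$ with $u\geq v$. Its mean over $(\epsilon_v,\epsilon'_v)$ is at most
\[
\kappa=\tfrac12\big(1+\tfrac14|1+\zeta_0|^2\big)<1 .
\]
Integrating in the order $v=0,1,\dots$ shows that the expectation is at most $\kappa^h$. By \eqref{lower} we get $\|\chi\|_{F,F'}\geq\kappa^{-h/4}$, which contradicts \eqref{smallschur}. The claim follows. By \eqref{transfer} there is now $\theta<1$ with
\begin{equation}\label{gain}
\big\|\bX_h\bY_h|_{H_h}\big\|\leq C\theta^h\qquad(h\geq1).
\end{equation}

\emph{Step 4: condition (A2).} We have
\[
\Delta_{il}(c)=P_{il}(c)(1-Z_{c+1})+P_{il}(c)(1-Z_{-c-1})Z_{c+1}.
\]
Call the first term $\Delta'$. By the definition of $h$ there are integers $p,q$ with $p+q=c+1$, $[p,p+h-1]\subset[-c_1,c_1]$ and $[q-h+1,q]\subset[-c_2,c_2]$. Thus
\[
P_{ij}(c_1)\Delta'P_{jl}(c_2)=P_{ij}(c_1)\,(X_{p+h-1}\cdots X_p)(Y_{q-h+1}\cdots Y_q)\,\Delta'\,P_{jl}(c_2).
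\]
Conjugate by a product of $O(c_1+c_2)$ of the diagonal matrices $\tau^{\pm1}$, chosen to shift $p$ and $q$ to $0$. The two brackets become $\bX_h$ and $\bY_h$. Since $h\leq c$, the range of $\Delta'$ is carried into $H_h$. Now \eqref{gain} and Step 1 give the required bound. The second term is treated in the same way with $x^{-1}$ in place of $x$. The bound for the opposite order follows by passing to the contragredient and taking adjoints.
\end{proof}

\section{From root subgroups to the whole group}\label{sec:global}

Throughout this section $R$ has an averaging system of size $m$, and $\pi$ is a subexponential representation of $G=E_n(R)$ with $n>6m$. We show that the hypothesis of Lemma \ref{criterion} holds. For operators depending on an integer $D$, we write $Q\approx Q'$ if $\|Q-Q'\|$ decays exponentially in $D$.

\subsection{Opposite unipotent groups}

Consider a finite ordered family of blocks, at most one of them unmarked, such that any three of them omit at least $m$ indices. An array $\bd=(d_{ij})_{i<j}$ of non-negative integers is \emph{admissible} if $d_{ij}+d_{jl}\leq d_{il}$ for $i<j<l$. Let $N^+(\bd)$ be the group of block upper unitriangular matrices whose $(i,j)$ block has entries in $A_{d_{ij}}$, and let $N^-(\bd)$ be its transpose. Put
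\[
\Gamma^\pm(\bd)=\Big(\prod_i\Lambda_i\Big)N^\pm(\bd),\qquad\Gamma^\pm=\bigcup_{\bd}\Gamma^\pm(\bd),\qquad\bd_D=\big((j-i)D\big)_{i<j}.
\]
Apply Lemma \ref{product} repeatedly, adding the groups $U_{ij}$ in order of decreasing $|j-i|$. This shows that $\Gamma^\pm(\bd)$ has a Kazhdan projection $P^\pm(\bd)$, of norm $\e^{o(\max d_{ij})}$. The same lemma shows that if an admissible $\bd'$ is obtained from $\bd$ by raising $d_{il}=c$ to $c+1$, then
\begin{equation}\label{raise}
P^+(\bd)-P^+(\bd')=P^+(\bd)\Delta_{il}(c).
\end{equation}

\begin{prop}\label{limit}
Take four blocks $B_0,B_1,B_2,B_3$ as above, with $B_0$ unmarked. There is $T\in\cC(G)$ with the following properties.
\begin{enumerate}
\item $T$ is left invariant under $\Gamma^+$ and right invariant under $\Gamma^-$.
\item Let $Q_D^\pm$ be Kazhdan projections, of norm $\e^{o(D)}$, of groups between $\Gamma^\pm(\bd_D)$ and $\Gamma^\pm$. Then $Q_D^+Q_D^-\approx T$.
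\item $T$ commutes with the elementary group $E_{B_0}(R)$ of the block $B_0$.
\end{enumerate}
The same holds with $+$ and $-$ exchanged.
\end{prop}

\begin{proof}
Let $W$ have norm $\e^{o(D)}$ and be left invariant under $\Gamma^-(\bd_D)$. We first prove that
\begin{equation}\label{onestep}
P^+(\bd_D)W\approx P^+(\bd_{D+1})W .
\end{equation}
In each use of (A2) below, the middle block is marked and $h\geq D-2$.

For admissible $\bd$ between $\bd_D$ and $\bd_{D+1}$ we have
\begin{equation}\label{insert}
P^+(\bd)W-P^+(\bd)P_{23}(2D)W=\sum_{c=d_{23}}^{2D-1}P^+(\bd)\,P_{13}(2D)\Delta_{23}(c)P_{21}(D)\,W\approx0 .
\end{equation}
We pass from $\bd_D$ to $\bd_{D+1}$ by unit steps, raising the entries in the order
\[
d_{03},\ d_{13},\ d_{23},\ d_{02},\ d_{12},\ d_{01}.
\]
Every intermediate array is admissible.

First insert $P_{23}(2D)$ using \eqref{insert}. By \eqref{raise}, raising $d_{i3}=c$ for $i\in\{0,1\}$ changes the product by
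\[
P^+(\bd)\,P_{i2}(d_{i2})\Delta_{i3}(c)P_{23}(2D)\,W\approx0 .
\]
Raising $d_{23}$ changes nothing, since $P_{23}(2D)$ absorbs $P_{23}(D+1)$. Now remove $P_{23}(2D)$ using \eqref{insert}. Finally, raising $d_{il}=c$ for $l\leq2$ changes the product by
\[
P^+(\bd)\,P_{i,l+1}(d_{i,l+1})\Delta_{il}(c)P_{l+1,l}(D)\,W\approx0 .
\]
This proves \eqref{onestep}.

Since (A2) covers both orders, the same argument works with $+$ and $-$ exchanged, and with all products reversed. Hence $T_D=P^+(\bd_D)P^-(\bd_D)$ satisfies $T_D\approx T_{D+1}$, and $T_D\approx T$ for some $T\in\cC(G)$. Part 1 is clear. Part 2 follows from
\[
Q_D^+Q_D^--T=Q_D^+(T_D-T)Q_D^- .
\]
For $g\in E_{B_0}(R)$ and large $D$, the group $g\Gamma^\pm(\bd_{2D})g^{-1}$ lies between $\Gamma^\pm(\bd_D)$ and $\Gamma^\pm$. So $\pi(g)T_{2D}\pi(g)^{-1}\to T$ by part 2, which gives part 3.
\end{proof}

\subsection{Decay on a subgroup of finite index}

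We next show that $E_{B_0}(R)$ acts through a finite quotient on the eigenspaces of $T$ with large eigenvalue.

\begin{prop}\label{decay}
Let $T$ be either of the operators in Proposition \ref{limit}, and suppose that $|B_0|\geq5$. For each $\eta>0$ there is an ideal $I$ of finite index such that, for each $a\in I$ and all distinct $\alpha,\beta\in B_0$,
\[
\big\|(\pi(e_{\alpha\beta}(a))-1)T^j\big\|=O(\eta^j)\qquad(j\to\infty).
\]
\end{prop}

\begin{proof}
We treat the first operator; the other is symmetric. Let $w$ be a weight that bounds $\pi$. In an ultrapower, let $V=\ker(T-\lambda)$ be non-zero, with $|\lambda|\geq\eta$. It is invariant under $E_{B_0}(R)$.

\emph{Step 1: a bound for characters.} Take distinct $\alpha,\beta,\beta'\in B_0$ and $\gamma\in B_1$. Put $z(a)=\pi(e_{\alpha\beta}(a))|_V$ and $z'(a)=\pi(e_{\alpha\beta'}(a))|_V$, and let $\cB$ be the closed commutative algebra that they generate. By \eqref{steinberg} and the invariance of $T$,
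\begin{equation}\label{factor}
z'(ab)=\lambda^{-2}\,T\pi(e_{\alpha\gamma}(a))\cdot\pi(e_{\gamma\beta'}(b))T\big|_V .
\end{equation}
Let $\omega$ be a character of $\cB$ and put $\chi=\omega\circ z$. For $r\in R$, conjugation by $e_{\beta'\beta}(-r)$ is an automorphism of $\cB$ which sends $z'(a)$ to $z'(a)z(ar)$. Hence $a\mapsto\chi(ar)$ is a quotient of two characters of the form $\omega'\circ z'$, and Lemma \ref{characters} applies to each of them through \eqref{factor}.

The characters $a\mapsto\chi(ar)$ form a group which separates the points of $R/J$, where
\[
J=\{a\in R:\chi(aR)=\{1\}\}.
\]
So they are dense in the dual group of $R/J$. It follows that \emph{every} character $\psi$ of $R/J$ satisfies
\begin{equation}\label{allchars}
\|\psi\|_{F,F}\leq\big(\eta^{-1}\|T\|\,w(\ell)\big)^4
\end{equation}
whenever all elementary matrices with entry in $F$ have length at most $\ell$.

\emph{Step 2: the index of $J$ is bounded.} The bounds in this step do not depend on $\lambda$ or $\omega$. Let $q$ be the characteristic of $R/J$, or any positive integer if the characteristic is $0$. There is a character $\psi$ of $R/J$ with $\psi(1)=\e^{2\pi i/q}$. Take $F=\{0,\dots,q-1\}$. Then $\|\psi\|_{F,F}\geq\sqrt q$ by \eqref{lower}, and $\ell=O(\log(2q))$ by (E1). So \eqref{allchars} shows that the characteristic is positive and bounded.

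Let $p$ be a prime dividing it, and let $x$ belong to a fixed finite generating set of $R$. Suppose that $1,x,\dots,x^{2d-2}$ are linearly independent in $R/(J+pR)$. Then there is a character $\psi$ of $R/J$ with
\[
\psi\Big(\sum_{u=0}^{2d-2}c_ux^u\Big)=\e^{2\pi ic_{d-1}/p}\qquad(c_u\in\Z).
\]
The pairing $\psi(ab)$ is non-degenerate on the polynomials in $x$ of degree less than $d$, taken modulo $p$. So $\|\psi\|_{F,F}\geq p^{d/2}$ for every set $F$ of representatives of these polynomials.

We can choose $F$ with $\ell=O(pd)$. Indeed, let $g=\left(\begin{smallmatrix}x&-1\\1&0\end{smallmatrix}\right)\in E_2(R)$. By Horner's rule, the vectors $\sum_{u<d}c_ug^u\binom10$ with $0\leq c_u<p$ have length $O(pd)$ in $G\supset E_2(R)\ltimes R^2$. Their first coordinates form a set of representatives, because the first coordinate of $g^u\binom10$ is monic of degree $u$. One commutator isolates this coordinate.

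Now \eqref{allchars} bounds $d$. Thus each generator satisfies a non-zero polynomial of bounded degree in $R/(J+pR)$, and this ring has bounded size. As the characteristic of $R/J$ is bounded, so is its size.

\emph{Step 3: conclusion.} Let $I$ be the intersection of all ideals whose index obeys this bound. For $a\in I$ we have $\omega(z(a))=1$ for all $\omega$, so $z(a)=1$ by Lemma \ref{characters}. Hence $E_{B_0}(R,I)$ acts trivially on every eigenspace with $|\lambda|\geq\eta$.

Given $a\in I$, choose a homomorphism $SL_3(\Z)\ltimes\Z^3\to E_{B_0}(R)$ whose image contains $e_{\alpha\beta}(a)$. The intersection $\Gamma_0$ of this image with $E_{B_0}(R,I)$ has finite index in the image, by (E3). By Proposition \ref{base} and Lemma \ref{finiteindex}, $\Gamma_0$ has a Kazhdan projection $P_0$, and it commutes with $T$.

If $T(1-P_0)$ had spectral radius at least $\eta$, the ultrapower would contain an eigenvector $\xi\neq0$ of $T$ with $|\lambda|\geq\eta$ and $P_0\xi=0$. This is impossible, since $\Gamma_0$ fixes $\xi$. As $\pi(e_{\alpha\beta}(a))-1=(\pi(e_{\alpha\beta}(a))-1)(1-P_0)$, the proposition follows.
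\end{proof}

\subsection{Two factorisations}

\begin{thm}\label{synthesis}
If $R$ has an averaging system of size $m$ and $n>6m$, then $E_n(R)$ has \Tse.
\end{thm}

\begin{proof}
Divide the indices into seven blocks $B_{-3},\dots,B_3$, of which only $B_0$ is unmarked. Let $P_D^\pm=P^\pm(\bd_D)$ for this family, and put
\[
M=B_{-3}\cup\dots\cup B_0,\qquad M'=B_0\cup\dots\cup B_3 .
\]
Let $P_{M,D}^\pm\in\cC(E_M(R))$ be the corresponding projections for the family $B_{-3},\dots,B_0$. Proposition \ref{limit}, with the order of these blocks reversed, shows that $P^+_{M,D}P^-_{M,D}$ converges to some $S\in\cC(E_M(R))$.

The group $\Gamma^+(\bd_D)$ has a normal subgroup generated by $\Lambda_1,\Lambda_2,\Lambda_3$ and the $U_{ij}(A_{(j-i)D})$ with $i<j$ and $j\geq1$. Apply (A1) to each pair of blocks, regarding $B_i$ as unmarked when $i\leq0$. With Lemma \ref{product}, this shows that the normal subgroup has a Kazhdan projection $Q_D^+$ of norm $\e^{o(D)}$, and that $P_D^+=P_{M,D}^+Q_D^+$. Similarly $P_D^-=Q_D^-P_{M,D}^-$.

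Now apply Proposition \ref{limit} to the four blocks $M,B_1,B_2,B_3$. It gives $Q_D^+Q_D^-\approx T$, where $T$ commutes with $E_M(R)$. Therefore
\[
P_D^+P_D^-\approx P_{M,D}^+\,T\,P_{M,D}^-=T\,P_{M,D}^+P_{M,D}^-\longrightarrow TS .
\]
The same argument with $M'$ in place of $M$ gives a second factorisation of this limit,
\[
W:=TS=T'S'\in\cC(G).
\]
Here $T'$ is the operator of Proposition \ref{limit} for the blocks $M',B_{-1},B_{-2},B_{-3}$, with $+$ and $-$ exchanged. We have $TS=ST$ and $T'S'=S'T'$.

The set
\[
G_0=\{g\in G:\|(\pi(g)-1)W^j\|\to0\text{ as }j\to\infty\}
\]
is a subgroup. Apply Proposition \ref{decay} to $T$ and to $T'$, with $\eta$ so small that $\eta\|S\|<1$ and $\eta\|S'\|<1$. We obtain an ideal $I$ of finite index such that $G_0$ contains $e_{\alpha\beta}(I)$ whenever $\alpha,\beta$ both lie in $M$ or both lie in $M'$. Since $M\cap M'\neq\emptyset$, relation \eqref{steinberg} shows that $G_0$ contains $e_{\alpha\beta}(I^2)$ for all $\alpha\neq\beta$. By (E2) and (E3), $G_0$ has finite index in $G$.

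Let $g_1,\dots,g_q$ represent $G/G_0$, and put $W_j=q^{-1}\sum_i\pi(g_i)W^j\in\cC(G)$. For $g\in G$ write $gg_i=g_{\sigma(i)}h_i$, with $\sigma$ a permutation and $h_i\in G_0$. Then
\[
(\pi(g)-1)W_j=\frac1q\sum_i\pi(g_{\sigma(i)})(\pi(h_i)-1)W^j\longrightarrow0,
\]
and Lemma \ref{criterion} applies.
\end{proof}

\section{The universal lattices}\label{sec:induction}

It remains to construct an averaging system for a polynomial ring. We first treat Laurent polynomials, one variable at a time.

\begin{lemma}\label{step}
If $m\geq3$ and $E_m(K)\ltimes K^m$ has \Tse, then so does $G=E_{7m}(R)\ltimes R^{7m}$, where $R=K[x^{\pm1}]$.
\end{lemma}

\begin{proof}
Realise $G$ in $E_{7m+1}(R)$, using seven marked blocks $B_1,\dots,B_7$ and an unmarked block $B_0$ of size one, so that $R^{7m}=\prod_jU_{0j}(R)$. Let $\pi$ be a subexponential representation of $G$. By Proposition \ref{laurent} and Theorem \ref{synthesis}, $E_{7m}(R)$ has a Kazhdan projection $P$.

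Proposition \ref{laurent} also applies to $G$ and the blocks $B_0,B_j,B_l$. Let $Q=\prod_{j=1}^7P_{0j}(c_j)$ with all $c_j\in\{D,D+1\}$; the factors commute. Raising one $c_l$ from $D$ to $D+1$ changes $QP$ by
\[
Q\,P_{0j}(D)\Delta_{0l}(D)P_{jl}(D)\,P,
\]
where $j$ is any index other than $0$ and $l$. This is exponentially small by (A2). Hence $\big(\prod_jP_{0j}(D)\big)P$ converges to some $W\in\cC(G)$, which is left invariant under the normal subgroup $R^{7m}$. Then $PW$ is left invariant under $G$, and Lemma \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $L=\Z[t_1^{\pm1},\dots,t_k^{\pm1}]$ and $m'=3\cdot7^k$. By Proposition \ref{base} and Lemma \ref{step}, the group $E_{m'}(L)\ltimes L^{m'}$ has \Tse.

Embed $R=\Z[x_1,\dots,x_k]$ in $L$ by $x_i\mapsto t_i+t_i^{-1}$. Then $L$ is obtained from $R$ by successively adjoining a root of each monic polynomial $t^2-x_it+1$. So $L$ is free of rank $2^k$ over $R$, and $\operatorname{Hom}_R(L,R)\cong L$ as $L$-modules. A choice of basis embeds $\Lambda=E_{m'}(L)$ in $E_m(R)$, where $m=2^km'=3\cdot14^k$. The semidirect products of $\Lambda$ with the columns and with the rows of length $m$ over $R$ are both isomorphic to $E_{m'}(L)\ltimes L^{m'}$.

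Take $A_d=R$ for all $d$. Then (A1) follows from Lemma \ref{product}, and (A2) holds because $\Delta_{il}(c)=0$. So $R$ has an averaging system of size $m$, and $E_n(R)$ has \Tse\ for $n>18\cdot14^k$ by Theorem \ref{synthesis}.

Suslin's theorem \cite{Su} gives $E_n(R)=SL_n(R)$. The elementary group over any commutative ring with $k$ generators is a quotient of this group. Lemmas \ref{finiteindex} and \ref{criterion} complete the proof.
\end{proof}

\appendix

\section{The group $SL_3(\Z)\ltimes\Z^3$}

We prove Proposition \ref{base}. Let $\pi$ be a subexponential representation of $SL_3(\Z)\ltimes\Z^3$, and let $P$ be the Kazhdan projection of $SL_3(\Z)$. Let $\nu_N$ be the uniform probability measure on $\{0,\dots,N-1\}$. On $\Z^2\subset\Z^3$ put
\[
f=(\nu_N-\nu_{N^2})\otimes\nu_N,
\]
and let $f_t$ be the image of $f$ under $e_{12}(t)$. We write $\E_t$ for the mean over $0\leq t<N^4$.

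\begin{lemma}\label{fourier}
We have $\sup_{\theta\in(\mathbb R/\Z)^2}\E_t|\hat f_t(\theta)|^2=O(N^{-1/2})$.
\end{lemma}

\begin{proof}
The Fourier transform is $\hat f_t(\theta)=(\hat\nu_N-\hat\nu_{N^2})(\theta_1)\,\hat\nu_N(\theta_2+t\theta_1)$. Let $\vartheta$ be the distance from $\theta_1$ to $\Z$. If $\vartheta\leq N^{-3}$ or $\vartheta\geq N^{-1/2}$, the first factor is $O(N^{-1/2})$. Otherwise, expanding the Fej\'er kernel gives
\[
\E_t|\hat\nu_N(\theta_2+t\theta_1)|^2\leq\frac1N\sum_{|j|<N}|\hat\nu_{N^4}(j\vartheta)| .
\]
At most $2N\vartheta+3$ of the points $j\vartheta$ are at distance less than $\vartheta/2$ from $\Z$. Each of the other terms is at most $(N^4\vartheta)^{-1}\leq N^{-1}$. So the right hand side is $O(N^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
We use the classical transference argument. The $f_t$ are supported in $[-L,L]^2$, where $L=2N^5$. By (E1), $\|\pi(u)\|\leq N^{o(1)}$ for $u\in[-2L,2L]^2$. Given a vector $v$, put $\xi(u)=\pi(u)v$ on this square and $\xi(u)=0$ elsewhere. For $u\in[-L,L]^2$ we have
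\[
\pi(f_t)v=\pi(-u)\sum_yf_t(y)\xi(u+y).
\]
Take squared norms and average over $u$ and $t$. Plancherel's theorem and Lemma \ref{fourier} give
\[
\E_t\|\pi(f_t)v\|^2\leq N^{-1/2+o(1)}\|v\|^2 .
\]
For every $t$ we have $\pi(f)P=\pi(e_{12}(-t))\pi(f_t)P$. By (E1) again, $\|\pi(f)P\|\leq N^{-1/4+o(1)}$. Hence the difference between
\[
Q_N=\pi(\nu_N\otimes\nu_N\otimes\nu_N)P\quad\text{and}\quad Q_N'=\pi(\nu_{N^2}\otimes\nu_N\otimes\nu_N)P
\]
tends to $0$ in norm.

The matrix $e_{12}(1)$ moves the second measure by at most $2/N$ in $\ell^1$-norm. So $\|(\pi(e_{12}(1))-1)Q_N'\|\leq N^{-1+o(1)}$, and therefore $(\pi(e_{12}(1))-1)Q_N\to0$. By symmetry the same holds for every $e_{\alpha\beta}(1)$. A unit translation moves the first measure by $2/N$ in $\ell^1$-norm, so the same holds for the generators of $\Z^3$. Lemma \ref{criterion} now applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFH} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).

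\bibitem{CK} I. Chatterji and M. Kassabov, \emph{Examples of finitely presented groups with strong fixed point properties and property (T)}, arXiv:2601.22907.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).

\bibitem{Hi} E. Hille, \emph{On the theory of characters of groups and semi-groups in normed vector rings}, Proc. Nat. Acad. Sci. USA 30 (1944).

\bibitem{vdK} W. van der Kallen, \emph{Another presentation for Steinberg groups}, Indag. Math. 39 (1977).

\bibitem{dLdlS} T. de Laat and M. de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, arXiv:2303.01405.

\bibitem{La} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).

\bibitem{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).

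\bibitem{Mi1} M. Mimura, \emph{Fixed point properties and second bounded cohomology of universal lattices on Banach spaces}, J. Reine Angew. Math. 653 (2011).

\bibitem{Mi2} M. Mimura, \emph{Strong algebraization of fixed point properties}, arXiv:1505.06728.

\bibitem{Op1} I. Oppenheim, \emph{Banach property (T) for $SL_n(\Z)$ and its applications}, arXiv:2207.04407.

\bibitem{Op2} I. Oppenheim, \emph{Banach fixed point property for Steinberg groups over commutative rings}, arXiv:2307.11064.

\bibitem{dlS1} M. de la Salle, \emph{Strong property (T) for higher rank lattices}, Acta Math. 223 (2019), arXiv:1711.01900.

\bibitem{dlS2} M. de la Salle, \emph{A local characterization of Kazhdan projections and applications}, Comment. Math. Helv. 94 (2019).

\bibitem{Sh} Y. Shalom, \emph{The algebraization of Kazhdan's property (T)}, Proceedings of the International Congress of Mathematicians, Madrid 2006, Vol. II.

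\bibitem{Su} A. A. Suslin, \emph{On the structure of the special linear group over polynomial rings}, Math. USSR Izv. 11 (1977).

\bibitem{Ti} J. Tits, \emph{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris 283 (1976).

\bibitem{Va} L. Vaserstein, \emph{Bounded reduction of invertible matrices over polynomial rings by addition operations}, preprint.

\end{thebibliography}

\end{document}
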